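\documentclass[a4paper,11pt]{amsart}
\usepackage{mathrsfs}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\def\Or{\operatorname{O}}
\def\SO{\operatorname{SO}}
\def\SU{\operatorname{SU}}
\def\U{\operatorname{U}}
\def\Sp{\operatorname{Sp}}
\def\SL{\operatorname{SL}}
\def\Aut{\operatorname{Aut}}
\def\Int{\operatorname{Int}}
\def\End{\operatorname{End}}
\def\tr{\operatorname{tr}}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\frk}{\mathfrak{k}}

\begin{document}

\title{A dimension-free gap for invariants on spheres}
\author{Claude}
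\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed subgroup of $\Or(d)$, $d\geq 3$, which is not transitive on the unit sphere fixes a non-constant
harmonic polynomial whose degree is bounded by an absolute constant. For large $d$ the degree can be taken to be at
most $8$, and this is optimal. As a consequence we solve Bannai's problem on spherical designs which are orbits of finite
groups: their strength is bounded independently of $d$. Moreover, the upper limit of the maximal strength as
$d\to\infty$ is exactly $15$. We also give applications to the first eigenvalue and the diameter of quotients of spheres.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cH_k$ be the space of homogeneous harmonic polynomials of degree $k$ on $\bbR^d$. For a closed subgroup $G$ of
$\Or(d)$, the numbers $\dim\cH_k^G$ are part of the {\it dimension datum} $\mathscr{D}_G$, the function which sends an
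irreducible representation of $\Or(d)$ to the dimension of its $G$-fixed subspace. Put
\[\delta(G)=\inf\{k\geq 1:\ \cH_k^G\neq 0\}.\]
Then $\delta(G)=\infty$ exactly when $G$ is transitive on the sphere $S^{d-1}$. The inequality $\delta(G)>k$ says that
every $G$-invariant polynomial of degree at most $k$ is constant on $S^{d-1}$.

A non-empty finite subset of $S^{d-1}$ is a {\it $t$-design} if every polynomial of degree at most $t$ has the same
mean over this subset as over the sphere. Every orbit of a finite group $G$ is a $(\delta(G)-1)$-design, and special
orbits may do better. Let $t(d)$ be the supremum of those $t$ for which some orbit of some finite subgroup of $\Or(d)$ is
a $t$-design. Regular polygons show that $t(2)=\infty$. For $d\geq 3$ each $t(d)$ is known to be finite, and the
strongest known orbit is a $19$-design for the reflection group $W(H_4)$ (cf. \cite{GS}, \cite{Bannai}, \cite{HP}).
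A problem going back to Bannai asks whether $t(d)$ is bounded independently of $d\geq3$ (cf. \cite{Bannai}, \cite{HP},
\cite{BB}).

Two lines of earlier work come close to this problem. Guralnick and Tiep \cite{GT} and Tiep \cite{Tiep} studied the
groups for which small tensor powers decompose as they do for the ambient classical group. The condition that
$\delta(G)$ be large is weaker, since it sees only symmetric invariant tensors. It does not even force $\cH_2$ to be
irreducible, as $\U(d/2)$ shows. On the metric side, Green \cite{Green} showed that the diameter of $S^{d-1}/G$ tends to
$\pi/2$ for finite groups $G$ as $d\to\infty$. Gorodski, Lange, Lytchak and Mendes \cite{GLLM} then obtained a universal
positive lower bound for this diameter for all non-transitive closed subgroups. These results do not bound $\delta(G)$
by a constant. Our main theorem does.

\begin{theorem}\label{T:gap}
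There are absolute constants $D$ and $d_0$ with the following property. If $d\geq3$ and $G$ is a closed subgroup of
$\Or(d)$ which is not transitive on $S^{d-1}$, then $\delta(G)\leq D$. If moreover $d\geq d_0$, then $\delta(G)\leq 8$.
\end{theorem}

The number $8$ is attained by the real Clifford groups in dimension $2^m$. For orbits we also get the exact answer in
the limit.

\begin{theorem}\label{T:design}
We have $t(d)\leq 2D-1$ for every $d\geq 3$, and $t(d)\leq 15$ for every $d\geq d_0$. Moreover, $t(2^m)=15$ for all
sufficiently large $m$. In particular,
\[\sup_{d\geq3}t(d)<\infty\qquad\textrm{and}\qquad\limsup_{d\to\infty}t(d)=15.\]
\end{theorem}

Orbits of the real Clifford groups were known to give $7$-designs and $11$-designs (cf. \cite{Sidelnikov}, \cite{NRS}).
Theorem \ref{T:gap} has the following geometric corollary, whose second assertion recovers the theorem of \cite{GLLM}.

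\begin{corollary}\label{C:geometry}
Let $G$ be as in Theorem \ref{T:gap}. The first positive eigenvalue of the Laplacian on $G$-invariant functions on
$S^{d-1}$ is at most $D(D+d-2)$, and $S^{d-1}/G$ has diameter at least $\pi/D$. For $d\geq d_0$ these bounds improve to
$8(d+6)$ and $\pi/8$, and the eigenvalue bound is attained for infinitely many $d$.
\end{corollary}

The starting point is Yu's rigidity theorem for dimension data \cite{Yu}. It says that a sequence of closed subgroups
has a limit subgroup, and that the terms of a subsequence already contain the semisimple part of the limit. This rules
out non-transitive groups with $\delta\to\infty$ in a fixed dimension. Compactness is used in a similar way for diameters
in \cite{GLLM}. For sequences with $d\to\infty$ we pass to an irreducible normal subgroup, following the usual pattern
of reduction to primitive groups (cf. \cite{GT}, \cite{GLLM}). The new tool there is Lemma \ref{L:commuting}: if
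$\delta(G)>8$, then only a proportion $O(d^{-2})$ of the conjugates of a non-scalar symmetric operator can commute with
each other. Its prototype is the fourth moment of Pauli operators, studied for the Clifford group in \cite{ZKGG}.

The proof uses the classification of finite simple groups. We do not compute $D$ or $d_0$. The group $W(H_4)$ shows that
$D\geq 12$, and we do not know whether $D=12$ is admissible.

\smallskip

\noindent{\it Notation and conventions.}
\begin{enumerate}
\item We write $V=\bbR^d$ and $V_{\bbC}=V\otimes\bbC$. The transpose of $A\in\End(V)$ is $A^T$, and
$|A|^2=\tr(A^TA)$.
\item For a compact Lie group $G$, $G_0$ is the identity component and $\mu_G$ is the Haar probability measure.
\item The {\it span} of a subgroup of $\Or(d)$ is its real linear span in $\End(V)$. It is an algebra stable under
transposition. The span of an irreducible subgroup has dimension at least $d$.
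\item An orthogonal or unitary operator $g$ is called {\it isoclinic} if $g+g^{-1}$ is a scalar.
\end{enumerate}

\section{Normal subgroups and commuting conjugates}

In this section we recall the results to be quoted and prove three lemmas. The first result is in \cite{Yu}. Convergence
of dimension data is understood pointwise.

\begin{theorem}[Yu]\label{T:Yu}
Let $(H_n)$ be a sequence of closed subgroups of a compact Lie group. After passing to a subsequence and replacing its
terms by conjugates, there is a closed subgroup $H$ such that $[H_0,H_0]\subset H_n\subset H$ for all $n$ and
$\mathscr{D}_{H_n}\to\mathscr{D}_H$.
\end{theorem}

\begin{lemma}\label{L:normal}
Suppose that $\delta(G)>4$, and let $N$ be a normal subgroup of $G$. Then either $N$ is irreducible on $V$, or its span
is a division algebra.
\end{lemma}

\begin{proof}
The group $G$ permutes the $N$-isotypic components $V_i$ of $V$. Hence $\sum_i|x_i|^4$ is invariant, where $x_i$ is the
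component of $x$ in $V_i$. As it is constant on the sphere, there is only one component.

We may therefore identify $V$ with the space of $a\times b$ matrices over $\bbF=\bbR$, $\bbC$ or $\bbH$, with inner
product $\operatorname{Re}\tr(xy^*)$, so that the span $\mathcal{A}$ of $N$ is $M_a(\bbF)$ acting on the left. Let $P$
be the orthogonal projection of $\End(V)$ onto $\mathcal{A}$. Since $G$ normalizes $\mathcal{A}$, the quartic
$|P(\langle\cdot,x\rangle x)|^2$ is $G$-invariant. For Hermitian $A\in M_a(\bbF)$ we have
$\langle Ax,x\rangle=\operatorname{Re}\tr(Axx^*)$. So this quartic is a positive multiple of $\tr((xx^*)^2)$, which is
not constant on the sphere if $a,b\geq2$. Thus $b=1$ or $a=1$, and these are the two alternatives.
\end{proof}

\begin{lemma}\label{L:isoclinic}
If every element of a subgroup $N$ of $\Or(d)$ is isoclinic, then the span of $N$ is a division algebra.
\end{lemma}

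\begin{proof}
By linearity $A+A^T$ is a scalar for every $A$ in the span. In particular $A^TA$ is a scalar, and it is non-zero if
$A\neq0$.
\end{proof}

\begin{lemma}\label{L:commuting}
Suppose that $\delta(G)>8$. Let $A$ be a symmetric operator on $V$ which is not a scalar, and let $\mathcal{B}$ be a
commutative subalgebra of $\End(V)$. Then
\[\mu_G\{g\in G:\ gAg^{-1}\in\mathcal{B}\}\leq\frac{12}{(d+2)(d+6)}.\]
\end{lemma}

\begin{proof}
Let $E$ be the set on the left, and let $B\neq0$ be the traceless part of $A$. The polynomial
\[p(x)=\int_G\langle gBg^{-1}x,x\rangle^4\,d\mu_G(g)\]
is invariant of degree $8$. On the sphere it is therefore equal to its mean, which is the mean of
$\langle Bx,x\rangle^4$.

For a standard Gaussian vector $z$, the variable $\langle Bz,z\rangle$ is centred, and its second and fourth cumulants
are $2\tr B^2$ and $48\tr B^4$. Also $|z|^8$ has expectation $d(d+2)(d+4)(d+6)$. Using $(\tr B^2)^2\leq d\tr B^4$, we
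get for every unit vector $x$
\[p(x)=\frac{12(\tr B^2)^2+48\tr B^4}{d(d+2)(d+4)(d+6)}\leq\frac{12\tr B^4}{d(d+2)(d+6)}.\]

The symmetric operators $gBg^{-1}$, $g\in E$, commute. Let $v_1,\dots,v_d$ be an orthonormal basis of common
eigenvectors. For $g\in E$ we have $\sum_j\langle gBg^{-1}v_j,v_j\rangle^4=\tr B^4$, and for the other $g$ this sum is
non-negative. Hence
\[\mu_G(E)\tr B^4\leq\sum_jp(v_j)\leq\frac{12\tr B^4}{(d+2)(d+6)}.\qedhere\]
\end{proof}

Let $S$ be a finite simple group of Lie type with field parameter $q$ and characteristic $p$. Let $X$ be a long root
subgroup of $S$. For the unitary groups we mean a group of transvections with a given centre, and for the Suzuki and Ree
groups we mean the centre of a Sylow $p$-subgroup. Then $X$ is elementary abelian of order $q$. Define $b$ by the
following tables, where $n\geq7$ for the orthogonal groups.
\[\begin{array}{c|cccc}
S&\mathrm{PSL}_n&\mathrm{PSU}_n&\mathrm{PSp}_{2n}&\mathrm{P}\Omega^{\epsilon}_n\\ \hline
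b&n-1&n-1&n&n-3\end{array}\]
\[\begin{array}{c|ccccccccc}
S&G_2&{}^3D_4&F_4&E_6,{}^2E_6&E_7&E_8&{}^2B_2&{}^2G_2&{}^2F_4\\ \hline
b&3&5&8&11&17&29&3/2&2&11/2\end{array}\]
The next proposition collects known facts.

\begin{proposition}\label{P:Lie}
There are absolute constants $c_1,c_2>0$ such that, for all but finitely many $S$:
\begin{itemize}
\item[(1)] the Schur multiplier of $S$ has order prime to $p$;
\item[(2)] every non-trivial irreducible complex projective representation of $S$ has degree at least $c_1q^b$;
\item[(3)] $X$ has at most $c_2q^{2b-1}$ conjugates under $\Aut(S)$.
\end{itemize}
\end{proposition}

Part (1) is \cite[Theorem 5.1.4]{KL}. Part (2) is the bound of Landazuri, Seitz and Zalesskii, see
\cite[Theorem 5.3.9 and Table 5.3.A]{KL}. For (3), the $\Aut(S)$-conjugates of $X$ form at most two $S$-classes, and
$N_S(X)$ is a parabolic subgroup. In the four classical families the $S$-conjugates correspond to incident
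point--hyperplane pairs, isotropic points, points, and totally singular lines respectively. Their numbers are
$O(q^{2n-3})$, $O(q^{2n-3})$, $O(q^{2n-1})$ and $O(q^{2n-7})$. In the other families, in the order of the table, the
index of $N_S(X)$ is a polynomial in $q$ of degree $5,9,15,21,33,57,2,3,10$.

For the alternating groups we need the following (cf. \cite{Rasala}, \cite{HH}).

\begin{proposition}\label{P:alternating}
Let $n$ be large. A non-trivial irreducible complex representation of $A_n$ is either the deleted permutation module or
has degree at least $n(n-3)/2$. A faithful irreducible complex representation of the double cover $2.A_n$ has degree
at least $2^{n/2-2}$.
\end{proposition}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T:gap}]
We argue by contradiction, using sequences of subgroups.

\smallskip

{\it Step 1. Reduction to large dimension.}

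Fix $d\geq3$, and suppose that $H_n\subset\Or(d)$ are non-transitive closed subgroups with $\delta(H_n)\to\infty$. Let
$H$ be given by Theorem \ref{T:Yu}. Then $\dim\cH_k^H=\lim\dim\cH_k^{H_n}=0$ for all $k\geq1$. So $H$, and hence $H_0$,
is transitive on $S^{d-1}$.

The space of orbits of $[H_0,H_0]$ on $S^{d-1}$ is a homogeneous space of the torus $H_0/[H_0,H_0]$, so it is a torus.
The sphere fibres over it with connected fibres and is simply connected. Thus this torus is a point. Therefore
$[H_0,H_0]$ is transitive, and so is $H_n\supset[H_0,H_0]$ for $n$ in a subsequence. This is a contradiction.

Hence $\delta$ is bounded on the non-transitive subgroups of $\Or(d)$ for each $d\geq 3$, and it remains to prove the
last assertion of the theorem. Suppose that it fails. From now on, $G\subset\Or(d)$ runs through a sequence of
non-transitive closed subgroups with $\delta(G)>8$ and $d\to\infty$. We omit the index and pass to subsequences freely.
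The symbols $O$ and $o$ refer to this sequence. Note that $G$ is irreducible, because $\delta(G)>2$.

\smallskip

{\it Step 2. The reducible normal subgroups.}

Among the division algebras which are spans of normal subgroups of $G$, choose one of maximal dimension. Call it
$\bbD$, and let $N$ be a normal subgroup spanning it. Let $N'$ be any reducible normal subgroup. By Lemma
\ref{L:normal} its span has dimension at most $4$. So the span of $NN'$ has dimension at most $16<d$, and $NN'$ is
reducible. By Lemma \ref{L:normal} again and by maximality, $NN'$ spans $\bbD$. We conclude that
\begin{equation}\label{E:dichotomy}
\textrm{every normal subgroup of $G$ is irreducible or is contained in $\bbD$.}
\end{equation}

\smallskip

{\it Step 3. Reduction to the case that $G_0\subset\bbD$.}

Suppose that $G_0\not\subset\bbD$. The group $G_0$ is generated by its connected centre and the minimal non-trivial
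connected semisimple normal subgroups of $G$. One of these groups, say $K$, is not contained in $\bbD$, and so is
irreducible. It is not abelian, as $d>2$. Thus its Lie algebra $\frk$ is a sum of $m$ simple ideals of the same rank
$r$, permuted transitively by $G$. Put $\kappa=\dim\frk$.

The inner product $\tr(X^TY)$ on $\frk$ is $G$-invariant, so it is a multiple of the Killing form. Let
$X_1,\dots,X_\kappa$ be an orthonormal basis. Then $\sum_iX_i^TX_i$ is a scalar $c$, and $cd=\kappa$. For a unit vector
$x$ put
\[M(x)=(\langle X_ix,X_jx\rangle)_{i,j}.\]
This matrix is positive semidefinite, of trace $c$ and rank $\dim Kx$. The quartic $\tr M(x)^2$ is $G$-invariant, so it
equals its mean over the sphere. For any operator $B$, the mean of $\langle Bx,x\rangle^2$ is at most
$((\tr B)^2+2|B|^2)/d^2$. Also $\sum_{i,j}|X_i^TX_j|^2=c^2d$. Hence
\begin{equation}\label{E:gram}
\tr M(x)^2\leq\frac{\kappa+2c^2d}{d^2}=c^2\Big(\frac1\kappa+\frac2d\Big).
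\end{equation}

As a $K$-module, $V_{\bbC}$ is $U$ or $U\oplus\overline{U}$ with $U$ irreducible. Let $\lambda$ be the highest weight
of $U$ and $v$ a highest weight vector. Take for $x$ the unit vector proportional to $v+\overline{v}$. An element $Y$ of
the Cartan subalgebra satisfies $|Yx|=|\lambda(Y)|$. So $M(x)$ has an eigenvalue at least $|\lambda|^2$, while
$c=|\lambda|^2+2(\lambda,\rho)$, where $\rho$ is the half sum of the positive roots. If $\kappa$ is bounded, we may
assume that $\frk$ is fixed. Then $\lambda$ tends to infinity in the weight lattice and $|\lambda|^2/c\to1$. This
contradicts \eqref{E:gram}, since $\kappa\geq3$. Therefore $mr\to\infty$.

Let $s-1$ be the number of roots not orthogonal to $\lambda$. Then $\dim Kx\leq\dim Kv=s$ and $\kappa-s\geq mr-1$. Since
$\tr M(x)^2\geq c^2/s$, inequality \eqref{E:gram} gives
\begin{equation}\label{E:orbit}
d\leq\frac{2s\kappa}{\kappa-s}.
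\end{equation}
As $\kappa\leq4mr^2$, we obtain $d=O(m^3r^3)$.

The components $\lambda_1,\dots,\lambda_m$ of $\lambda$ are non-zero, because $\frk$ acts faithfully on $U$. Each of
their Weyl group orbits has at least $r+1$ elements, and $d$ is at least the product of the sizes of these orbits. So
$(r+1)^m=O(m^3r^3)$, which forces $m\leq3$ and $r\to\infty$. In particular the simple factors are classical, and the
Weyl orbit of each $\lambda_i$ has $O(r^3)$ elements. In the standard coordinates, this implies that all but at most
three coordinates of $\lambda_i$ are equal in type $A$, and are zero in types $B$, $C$, $D$. Hence $s=O(r)$.

Since $\kappa\geq r^2$, inequality \eqref{E:orbit} now gives $d=O(r)$. So $m=1$, and $\lambda$ has just one exceptional
coordinate. Thus $\lambda$ is a multiple of the highest weight of the natural module or of its dual. A proper multiple
gives $\dim U\geq r^2/2$, so $U$ is the natural module or its dual. This means that $K$ is $\SO(d)$, $\SU(d/2)$ or
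$\Sp(d/4)$. All three are transitive on the sphere, which is a contradiction.

From now on, we assume that $G_0\subset\bbD$.

\smallskip

{\it Step 4. Reduction to a product of quasisimple groups.}

Let $G_1$ be the centralizer of $\bbD$ in $G$, and put $Z=G_1\cap\bbD$. Both groups are normal in $G$. The group $Z$
lies in the centre of $\bbD$, which is $\bbR$ or $\bbC$, and it is central in $G_1$. The quotient $G_1/Z$ is finite,
since $G_0\subset\bbD$.

We first show that $G_1\neq Z$. Suppose otherwise, so that $G/Z$ embeds in $\Aut(\bbD)$. If $\bbD$ is commutative, then
the abelian group $Z$ has index at most $2$. If $\bbD\cong\bbH$, then $Z\subset\{\pm1\}$ and $G/Z$ is a closed subgroup
of $\SO(3)$. If it is all of $\SO(3)$, then $G=G_0Z\subset\bbD$. If not, it has a subgroup of index at most $60$ which
is cyclic or a circle, and the preimage of this subgroup is abelian. In each case the irreducibility of $G$ gives
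$d\leq120$, which is false.

Choose a minimal non-trivial normal subgroup $K/Z$ of $G/Z$ inside $G_1/Z$. By \eqref{E:dichotomy}, $K$ is irreducible.
The centre of $K$ is a reducible normal subgroup of $G$, so it equals $Z$.

Suppose that $K/Z$ is an elementary abelian $p$-group. The commutator is a non-degenerate alternating form on $K/Z$ with
values in the subgroup of order $p$ of $Z$. So $|K/Z|=p^{2a}$ for some $a$. The group $Z$ acts by a faithful character
on each irreducible $K$-submodule of $V_{\bbC}$. Such a submodule therefore has dimension $p^a$, and $p^a\leq d$.

The symplectic space $K/Z$ is a union of $p^a+1$ Lagrangian subspaces. To see this, identify it with
$\bbF_{p^a}^2$, equipped with the trace of the determinant form, and take the lines over $\bbF_{p^a}$. Hence $K$ is a
union of at most $d+1$ closed abelian subgroups. Given $h\in K$, one of them contains $ghg^{-1}$ for a set of $g\in G$
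of measure at least $1/(d+1)$. Lemma \ref{L:commuting}, applied to $h+h^{-1}$, shows that $h$ is isoclinic. By Lemma
\ref{L:isoclinic} the span of $K$ has dimension at most $4$. This contradicts the irreducibility of $K$.

So $K/Z$ is a product of $m$ isomorphic non-abelian simple groups, permuted transitively by $G$. Let $L_1,\dots,L_m$ be
the commutator subgroups of their preimages in $K$. They are finite quasisimple groups, they commute with each other, and
$K=ZL_1\cdots L_m$. As a $K$-module, $V_{\bbC}$ is $U$ or $U\oplus\overline{U}$, where
$U=U_1\otimes\cdots\otimes U_m$ and $U_i$ is a faithful irreducible representation of $L_i$. Since the $L_i$ are
conjugate in $G$, all $U_i$ have the same dimension $e\geq2$. Thus
\[e^m\leq d\leq2e^m.\]

\smallskip

{\it Step 5. Conclusion.}

Suppose first that $|L_1|$ is bounded. Then $e$ is bounded, so $m\to\infty$, while $m\leq\log_2d$. An element of
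$L_1L_2$ has at most $m^2|L_1|^2=o(d^2)$ conjugates in $G$, so it is isoclinic by Lemma \ref{L:commuting}. By Lemma
\ref{L:isoclinic}, $L_1L_2$ spans a real division algebra. This is impossible, because in $\bbR$, $\bbC$ and $\bbH$ the
centralizer of a non-abelian subgroup is commutative.

Hence we may assume that $|L_1|\to\infty$. We use the following claim, which is proved below.

\begin{claim}\label{Claim}
Let $L$ run through a sequence of finite quasisimple groups with $|L|\to\infty$, and let $W$ be a faithful irreducible
unitary representation of $L$ of dimension $e$. After passing to a subsequence, there are an element $a\in\bbR[L]$, a
commutative subalgebra $\mathcal{B}\subset\bbR[L]$ and a number $k=o(e^2)$ such that:
\begin{itemize}
\item[(1)] $a$ is fixed by the linear map extending $g\mapsto g^{-1}$, and is not a scalar on $W$;
\item[(2)] for every group $\Gamma$ with $\Int(L)\subset\Gamma\subset\Aut(L)$, the proportion of $\gamma\in\Gamma$
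with $\gamma(a)\in\mathcal{B}$ is at least $1/k$.
\end{itemize}
\end{claim}

Apply the claim to $L_1$ and $U_1$. The element $a$ acts on $V$ as a symmetric operator $A$ which is not a scalar. The
normalizer $N_G(L_1)$ has index $m$ in $G$, and its image in $\Aut(L_1)$ contains $\Int(L_1)$. So $gAg^{-1}$ lies in the
image of $\mathcal{B}$ for a set of $g$ of measure at least $1/(mk)$. Lemma \ref{L:commuting} gives
\[k\geq\frac{d^2}{12m}\geq\frac{e^{2m}}{12m}\geq\frac{e^2}{12}.\]
This contradicts $k=o(e^2)$.
\end{proof}

\begin{proof}[Proof of Claim \ref{Claim}]
Let $S=L/Z(L)$. Then $|S|\to\infty$. By the classification of finite simple groups, we may assume that all the $S$ are
alternating or all are of Lie type.

Let $S=A_n$, so that $\Aut(L)=S_n$. By Proposition \ref{P:alternating} there are three cases.
\begin{itemize}
\item Let $W$ be the deleted permutation module. Take for $a$ the sum of the elements of $A_{n-1}$. It has rank one on
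$W$ and has $n$ conjugates. So we may take $\mathcal{B}=\bbR[a]$ and $k=n$.
\item Let $L=A_n$ and $e\geq n(n-3)/2$. Take $a=(12)(34)$, which has at most $n^4$ conjugates. Let $\mathcal{B}$ be
generated by $\lfloor n/4\rfloor$ conjugates with disjoint supports. Then $k=O(n^3)$.
\item Let $L=2.A_n$. Take for $a$ a lift of a product of four disjoint transpositions. It is a non-central involution
with at most $2n^8$ conjugates. So we may take $\mathcal{B}=\bbR[a]$ and $k=2n^8$.
\end{itemize}
In each case $k=o(e^2)$.

Now let $S$ be of Lie type. We may assume either that the rank tends to infinity, or that the type is fixed and
$q\to\infty$. By Proposition \ref{P:Lie}(1), every $p$-subgroup of $S$ lifts uniquely to an isomorphic subgroup of $L$.
We identify $p$-subgroups with their lifts.

We first show that $X$ contains an element which is not isoclinic on $W$. If $p=2$, any involution of $X$ will do, since
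it is not central in $L$. Let $p$ be odd, and suppose that all elements of $X$, and hence of its conjugates in $L$, are
isoclinic. Then no non-trivial element of a conjugate of $X$ has the eigenvalue $1$.

Suppose that $q\to\infty$. Every character of $X$ occurring in $W$ is faithful, so $X$ is cyclic and $q=p$. In the root
subgroup $\SL_2(p)$ or $\mathrm{PSL}_2(p)$, a generator of $X$ is conjugate to $(p-1)/2$ of its powers. It therefore has
at least $(p-1)/2$ distinct eigenvalues. An isoclinic element has at most two, which is a contradiction.

Suppose that the rank tends to infinity. Then $S$ is classical. It contains an image of $\Sp_6(p)$ whose transvections
are long root elements. This follows from the inclusions $\Sp_6(p)\subset\SL_6(q)\subset\Omega^+_{12}(q)$ and
$\Sp_6(p)\subset\SU_6(q)$. Let $Y$ be a Lagrangian subspace of $\bbF_p^6$. The transvections
$\tau_y:w\mapsto w+(w,y)y$, $y\in Y$, generate an elementary abelian group isomorphic to $\operatorname{Sym}^2Y$, with
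$\tau_y$ corresponding to $y^2$. A character of this group occurring in $W$ has the form
$\tau_y\mapsto\exp(2\pi iQ(y)/p)$ for a quadratic form $Q$ on $Y$. Since $\dim Y=3$, there is $y\neq0$ with $Q(y)=0$.
Then $\tau_y$ has the eigenvalue $1$, again a contradiction.

Thus we can choose $g\in X$ which is not isoclinic. Put $a=g+g^{-1}$. Let $\mathcal{B}$ be generated by $M$ distinct,
pairwise commuting $L$-conjugates of $X$, with $M$ as large as possible. We have $M\geq1$. If the rank tends to
infinity, then $M\to\infty$, as one sees by taking root subgroups supported on different summands of a decomposition of
the natural module (an orthogonal one, if there is a form). In both cases $qM\to\infty$.

If $\gamma(X)$ is one of these $M$ subgroups, then $\gamma(a)\in\mathcal{B}$. By parts (3) and (2) of Proposition
\ref{P:Lie}, we may therefore take
\[k=\frac{c_2q^{2b-1}}{M}\leq\frac{c_2}{c_1^2}\cdot\frac{e^2}{qM}=o(e^2).\qedhere\]
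\end{proof}

\section{Some consequences}

We begin with the upper bound for orbits. The following observation is well known (cf. \cite{Bannai}, \cite{HP}).

\begin{lemma}\label{L:square}
No orbit of a finite group $G\subset\Or(d)$, $d\geq2$, on $S^{d-1}$ is a $2\delta(G)$-design.
\end{lemma}

\begin{proof}
Let $f\neq0$ be an invariant harmonic polynomial of degree $\delta(G)$. It is constant on the orbit and has mean zero on
the sphere. If the orbit is a $2\delta(G)$-design, then $f$ vanishes on it. So $f^2$ has mean zero on the sphere, which
is absurd.
\end{proof}

For the lower bound, let $d=2^m$ and $V=(\bbR^2)^{\otimes m}$. Let $\mathcal{C}_m\subset\Or(d)$ be the real Clifford
group, a finite group of shape $2_+^{1+2m}.\Or^+_{2m}(2)$ which contains $-1$. For a binary code $C\subset\bbF_2^n$ put
\[t_C=\sum_{c\in C}e_{c_1}\otimes\cdots\otimes e_{c_n}\in(\bbR^2)^{\otimes n},\]
where $e_0,e_1$ is the standard basis of $\bbR^2$. Regard $T_C=t_C^{\otimes m}$ as an element of $V^{\otimes n}$, and put
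$f_C(x)=\langle T_C,x^{\otimes n}\rangle$. We have $f_{C\oplus C'}=f_Cf_{C'}$, and $f_C=|x|^2$ for the repetition code of
length $2$.

By a theorem of Runge and of Nebe, Rains and Sloane \cite{NRS}, the homogeneous invariants of $\mathcal{C}_m$ of degree
$n$ are spanned by the $f_C$ with $C$ self-dual of length $n$. By \cite{Pless}, up to equivalence there are exactly four
indecomposable self-dual codes of length at most $14$, of lengths $2$, $8$, $12$ and $14$. Let $h_8,h_{12},h_{14}$ be the
harmonic projections of the $f_C$ for the last three codes. A decomposable code of length at most $14$ has a summand of
length $2$, so its $f_C$ has harmonic projection zero. Therefore $h_8,h_{12},h_{14}$ span the invariant harmonic
polynomials of degrees $1$ to $15$.

By averaging over the group, it follows that the orbit of a unit vector is a $15$-design if and only if the vector is a
common zero of $h_8,h_{12},h_{14}$. The idea of choosing the base point at zeros of invariants is from \cite{GS}, and for
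these groups it appears in \cite{NRS}. It remains to show that a real common zero exists.

For this we use the theorem of Nualart--Peccati and Peccati--Tudor \cite[Theorems 5.2.7 and 6.2.3]{NP}. Consider a
sequence of random vectors whose components are multiple Wiener integrals $I_n(u)$ of fixed orders $n\geq2$. Suppose that
the covariance matrices converge, and that for every component the contractions $u\otimes_ru$, $1\leq r<n$, tend to zero
in norm. Then the vectors converge in law to the centred Gaussian vector with the limiting covariance.

\begin{proposition}\label{P:Clifford}
For all sufficiently large $m$, the polynomials $h_8,h_{12},h_{14}$ are non-zero and have a common zero on $S^{d-1}$.
\end{proposition}

\begin{proof}
Let $C$ be one of the three codes, let $n$ be its length, and put $u=T_C/|T_C|$. For a non-empty proper subset $I$ of
$\{1,\dots,n\}$, a tensor of order $n$ can be viewed as a matrix with rows and columns indexed by the factors inside and
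outside $I$. We call this matrix a {\it flattening}.

A flattening of $t_C$ does not have rank one. Otherwise its support would be a product set, and $C$ would be
decomposable. So every flattening of the unit tensor $t_C/|t_C|$ has operator norm less than $1$. Taking $m$-th tensor
powers, we see that the operator norms of all flattenings of $u$ tend to zero. The same then holds for the symmetrization
$\tilde u$ of $u$. As the entries of $u$ are non-negative, we have $1/n!\leq|\tilde u|^2\leq1$.

Let $w$ be the orthogonal projection of $\tilde u$ onto the traceless symmetric tensors. It corresponds to a positive
multiple of $h_n$. Let $J$ be the operator from symmetric tensors of order $n-2$ to those of order $n$ which corresponds
to multiplication by $|x|^2$. Its adjoint $J^*$ is the contraction of two indices, and it corresponds to
$\Delta/(n(n-1))$. For $f$ homogeneous of degree $n-2$ we have
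\[\Delta(|x|^2f)=2(d+2n-4)f+|x|^2\Delta f,\]
and $|x|^2\Delta$ is positive semidefinite. Thus $J^*J\geq2d/(n(n-1))$. Since $\tilde u-w$ is the projection of
$\tilde u$ onto the image of $J$, we get
\[|\tilde u-w|^2\leq\frac{n(n-1)}{2d}|J^*\tilde u|^2.\]
Now $J^*\tilde u$ is obtained by applying a flattening of $\tilde u$ to the identity tensor, whose norm is $\sqrt d$.
Hence $|\tilde u-w|\to0$. It follows that $|w|$ is bounded away from zero, so $h_n\neq0$, and that the flattenings of $w$
tend to zero in operator norm.

Rescale so that $|w|=1$ and $h_n(x)=\langle w,x^{\otimes n}\rangle$. The norm of $w\otimes_rw$ is at most the operator
norm of a flattening of $w$ times $|w|$. So it tends to zero for $1\leq r<n$.

Let $z_0,\dots,z_3$ be independent standard Gaussian vectors in $V$. Define random forms on $\bbR^4$ by
\[F_n(y)=h_n(y_0z_0+\cdots+y_3z_3),\qquad n=8,12,14.\]
Since $w$ is traceless, $F_n(y)$ is the multiple Wiener integral $I_n(w\otimes y^{\otimes n})$ over $V\otimes\bbR^4$.
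The covariance of $F_n(y)$ and $F_n(y')$ is $n!\langle y,y'\rangle^n$, and forms of different degrees are uncorrelated.

Apply the theorem quoted above to the values at a finite set of points on which forms of these degrees are determined.
We find that $(F_8,F_{12},F_{14})$ converges in law to a Gaussian triple of forms with these covariances. The
coefficients of the limit are independent Gaussian variables of positive variance. Its law therefore gives positive mass
to every non-empty open set of triples.

By the implicit function theorem, all triples close enough to
\[(y_1y_0^7,\ y_2y_0^{11},\ y_3y_0^{13})\]
have a common real zero near $(1,0,0,0)$. So for large $m$, with positive probability, $F_8,F_{12},F_{14}$ have a common
zero $y\neq0$. The vectors $z_i$ are almost surely linearly independent. Hence $\sum y_iz_i$ is a non-zero common zero of
$h_8,h_{12},h_{14}$, and we normalize it.
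\end{proof}

\begin{proof}[Proof of Theorem \ref{T:design}]
A finite group is not transitive on the sphere. So the upper bounds follow from Theorem \ref{T:gap} and Lemma
\ref{L:square}. By Proposition \ref{P:Clifford}, for large $m$ some orbit of $\mathcal{C}_m$ is a $15$-design.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:geometry}]
Put $\delta=\delta(G)$. The first positive invariant eigenvalue is $\delta(\delta+d-2)$. For the real Clifford groups
with $m$ large we have $\delta=8$. This proves the assertions about eigenvalues.

Choose a non-zero $f\in\cH_\delta^G$, and constants $\alpha,\beta$ such that $\phi=\alpha f+\beta$ maps the sphere onto
$[-1,1]$. On a great circle, $\phi$ is a trigonometric polynomial of degree at most $\delta$. The Bernstein--Szeg\H{o}
inequality gives $(\phi')^2\leq\delta^2(1-\phi^2)$. Thus $\arccos\phi$ is a $G$-invariant $\delta$-Lipschitz function
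with range $[0,\pi]$. Hence the diameter of $S^{d-1}/G$ is at least $\pi/\delta$.
\end{proof}

Since Theorem \ref{T:gap} allows infinite groups, it also applies to projective designs. A finite set of lines in
$\bbC^n$ is a {\it complex projective $t$-design} if every polynomial of bidegree $(t,t)$ in $(z,\overline z)$ has the
same mean over unit vectors on these lines as over the unit sphere.

\begin{proposition}
Let $n\geq2$. If an orbit of a finite subgroup $G$ of $\U(n)$ on $\bbC\mathrm{P}^{n-1}$ is a complex projective
$t$-design, then $t\leq D-1$. If $2n\geq d_0$, then $t\leq7$.
\end{proposition}

\begin{proof}
The group $\U(1)G$ is not transitive on $S^{2n-1}$. Put $k=\delta(\U(1)G)$, and let $f\neq0$ be a real invariant harmonic
polynomial of degree $k$. It has bidegree $(k/2,k/2)$, so $f^2$ has bidegree $(k,k)$. As in Lemma \ref{L:square}, the
orbit is not a $k$-design. The conclusion follows from Theorem \ref{T:gap}.
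\end{proof}

\end{document}
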